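\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,algorithm}
\usepackage[noend]{algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\RR}{\mathcal{R}}

\title{Approximation Schemes for Balanced Partitioning\\ and Unique Games on Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give the first bicriteria \emph{polynomial-time approximation scheme} (PTAS) for \emph{$k$-balanced partitioning} on planar graphs when $k$ is part of the input. The parts have at most $(1+\delta)\lceil n/k\rceil$ vertices, and the cut is within a factor $1+\eps$ of the best perfectly balanced cut. The best published ratio for this imbalance was $O(\log n)$. The scheme rests on a structure theorem. We grow moats around one vertex of the dual graph and show that every edge set, after the addition of shortest dual paths of $\eps$ times its weight, conforms to a recursive decomposition whose boundaries consist of $O(1/\eps)$ pieces of moats and shortest paths. The same theorem gives a PTAS for minimizing the violated constraints of a \emph{unique game} and for \emph{uniform metric labeling}, with any number of labels, on planar graphs and graphs of bounded genus. For these two problems the exponent of the running time is $O(1/\eps)$, which we show to be essentially optimal under the Exponential Time Hypothesis.
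\end{abstract}

\section{Introduction}

Dividing a graph into equal pieces along few edges is a basic task in parallel computing and in divide-and-conquer algorithms. In the \emph{$k$-balanced partitioning} problem we are given an $n$-vertex graph with edge weights and an integer $k$. We seek a partition of the vertices into $k$ parts, each of size at most $\lceil n/k\rceil$, that minimizes the weight of the edges between different parts. Planar inputs are of special interest because they include the two-dimensional meshes of finite element computations.

With perfect balance the problem is NP-hard to approximate within any finite factor~\cite{AR06}, and within $n^c$ for any $c<1/2$ even on solid grids~\cite{Fel13}. One therefore allows larger parts and compares the cut with the best perfectly balanced one. For parts of size $2\lceil n/k\rceil$, the ratio $O(\sqrt{\log n\log k})$ is achievable in general~\cite{KNS09}, and a constant ratio on planar graphs~\cite{ENRS99,KPR93}. For parts of size $(1+\delta)\lceil n/k\rceil$, Andreev and R\"acke~\cite{AR06} gave a polylogarithmic ratio. Feldmann and Foschini~\cite{FF15} improved it to $O(\log n)$ and obtained ratio $1$ on trees. Fox, Klein and Mozes~\cite{FKM15} obtained ratio $1+\eps$ on planar graphs for $k=2$. For general $k$, to our knowledge, $O(\log n)$ has remained the best published ratio on planar graphs, and it has been open whether they admit an approximation scheme. We show that they do.

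A similar gap exists for labeling problems. In a \emph{unique game}~\cite{Kho02}, each edge prescribes a permutation relating the labels of its ends. Minimizing the weight of the violated edges admits no constant-factor approximation under the Unique Games Conjecture, of which a proof was recently announced~\cite{OAI26}. Gupta and Talwar~\cite{GT06} gave an $O(\log n)$-approximation. For planar and minor-free graphs, Alev and Lau~\cite{AL17} obtained a constant ratio when the constraints are linear equations. For general permutations, their algorithm violates an $O(\sqrt\gamma)$ fraction of the edges when the optimum violates a $\gamma$ fraction (see also~\cite{Fil19}). In \emph{uniform metric labeling}, also known as Potts energy minimization, each vertex pays for its label and each edge pays if its ends disagree. The problem has a $2$-approximation~\cite{BVZ01,KT02}, and its special case multiway cut has a PTAS on planar graphs~\cite{BHKM12}. The maximization versions of these problems have planar PTASs~\cite{MM13,FLM15}, but those give no ratio for minimization, since the optimum can be tiny compared with the total weight.

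Two general methods produce approximation schemes for nonlocal problems on planar graphs. The first finds a \emph{spanner}, a subgraph of weight $O(\OPT)$ that contains a nearly optimal solution~\cite{Kle08,BHM11}. We know of no spanner for our problems, in which part sizes or label costs decide where the cut runs. The second embeds the graph into one of small treewidth. Le~\cite{Le26} recently achieved the optimal width $O(\log n/\eps)$, which yields a PTAS when the dynamic program is singly exponential in the width. Our dynamic programs must remember a label or a part size at every crossing of a separator, so logarithmic width would give only quasi-polynomial time. We need separators that are crossed a \emph{constant} number of times.

\subsection{Our results and techniques}

Throughout, $N$ denotes the length of the input and $0<\eps,\delta\le 1/2$. All algorithms are deterministic. Our main result is the following.

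\begin{theorem}\label{thm:part}
Given an edge-weighted planar graph and an integer $k$, we can compute in time $N^{O(1/\eps+\delta^{-1}\log\delta^{-1})}$ a partition into $k$ parts of size at most $(1+\delta)\lceil n/k\rceil$ whose cut weight is at most $1+\eps$ times the optimum of $k$-balanced partitioning.
\end{theorem}

An algorithm that is polynomial in $1/\delta$ as well does not exist unless $\mathrm{P}=\mathrm{NP}$~\cite{Fel13}.

We treat the labeling problems together. An instance of \emph{$\Delta$-bounded labeling} consists of a graph, a label set $L$, and a cost $c_v(a)\ge0$ for every vertex $v$ and label $a$. In addition, every edge $e=uv$ has a weight $w_e\ge 0$, a permutation $\pi_e$ of $L$, and a cost function $\theta_e$ satisfying
\[
\theta_e(a,\pi_e(a))=0,\qquad w_e\le\theta_e(a,b)\le\Delta w_e\quad\text{for } b\ne\pi_e(a).
\]
We seek $f:V\to L$ minimizing $\sum_v c_v(f(v))+\sum_{e=uv}\theta_e(f(u),f(v))$. The edge $e=uv$ is \emph{violated} if $f(v)\neq\pi_e(f(u))$. Unique games and uniform metric labeling have $\Delta=1$. Metric labeling is covered too, with $\Delta$ the ratio of the largest to the smallest distance between distinct labels. Some restriction on edge costs is necessary, since planar instances with arbitrary costs are inapproximable already for three labels~\cite{LSH16}.

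\begin{theorem}\label{thm:label}
On planar graphs, $\Delta$-bounded labeling has a $(1+\eps)$-approximation algorithm with running time $N^{O(\Delta/\eps)}$. The same holds on graphs of Euler genus $g$, with the constant in the exponent depending on $g$.
\end{theorem}

Both theorems follow from one structural statement, whose terms are defined in Sections~\ref{sec:defs} and~\ref{sec:moats}. Informally, a \emph{layered} graph is a plane graph whose edges are split into nested cycles, called moats. A \emph{clean} path is a piece of a moat that avoids $F\cup W$, a piece of a shortest dual path contained in $W$, or a single point. Only polynomially many paths can be clean, and they can be listed without knowing $F$.

\begin{theorem}\label{thm:structure}
Let $G$ be a layered graph and $m\ge1$ an integer. For every $F\subseteq E(G)$ there are a set $W\subseteq E(G)$ with $w(W)\le 2w(F)/m$ and a decomposition in which every boundary can be cut into at most $45m$ paths that are clean for $(F,W)$.
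\end{theorem}

Our method resembles the work of Bateni, Hajiaghayi and Marx~\cite{BHM11} on Steiner forest in two respects. In their prize-collecting clustering, growing moats color the edges, and a solution that crosses a moat is billed for its width. This bill justifies buying further edges. In their scheme for bounded treewidth, the dynamic program is confined to polynomially many states, each described by a few centers and radii. An optimal solution is then made to conform to these states by adding shortest paths that are charged to the solution itself.

We work in the dual graph, where cuts become networks. Instead of running their clustering algorithm, we grow a single cluster until every edge is colored. The prizes come from the unknown solution $F$ and appear only in the analysis. A stretch of moat that $F$ crosses at most $m$ times is a free separator, since the dynamic program can guess the crossings. A stretch that $F$ crosses many times collects enough prize to pay for cutting through it. From almost any point of a region we can thus reach the boundary by descending through crowded moats and then following a quiet one. Sperner's lemma selects two such routes that split the boundary evenly. Each purchase permanently uses up prize in proportion to its weight, so the error does not accumulate with the depth of the recursion.

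Other ingredients also have precedents. Charging a cut to points with $m$ crossings on both sides is Mitchell's idea of darkness for guillotine subdivisions of the Euclidean plane~\cite{Mit99}, and Theorem~\ref{thm:structure} can be read as a planar-graph counterpart of his theorem and of Arora's~\cite{Aro98}. Distance layers of the dual graph were used by Klein~\cite{Kle08}. The use of Sperner's lemma to keep boundaries short follows Dujmovi\'c et al.~\cite{DJM20}. The rounding of component sizes in Section~\ref{sec:part} is that of Feldmann and Foschini~\cite{FF15}.

Finally, the exponent in Theorem~\ref{thm:label} is nearly optimal for $\Delta=1$.

\begin{theorem}\label{thm:hard}
Assume the Exponential Time Hypothesis (ETH). For no constants $d,\beta>0$ does uniform metric labeling, or the minimization version of unique games, have a PTAS on planar graphs with running time $2^{O(1/\eps)^d}N^{O(1/\eps)^{1-\beta}}$.
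\end{theorem}

We do not address general minor-free graphs or label metrics with unbounded $\Delta$.

\section{Basic definitions}\label{sec:defs}

Graphs may have parallel edges but no loops. For an edge set $X$ we write $w(X)=\sum_{e\in X}w_e$. Input weights and costs are nonnegative integers. It suffices to prove the ratio $1+O(\eps)$, since $\eps$ can be rescaled.

We may assume that a planar input $G$ has $n\ge3$ vertices, is $2$-connected and has positive weights. Indeed, delete the edges of weight zero, and add at most $3n$ edges of weight $\eps/(3n)$ that make the graph $2$-connected and keep it planar. In a labeling instance, a new edge costs its weight when its ends have different labels. No solution becomes cheaper, and the optimum grows by at most $\eps$. A $(1+\eps)$-approximate solution of the new instance therefore costs at most $(1+\eps)(\OPT+\eps)$ in the old one. This is at most $(1+\eps)^2\OPT$ if $\OPT\ge1$. If $\OPT=0$, the cost is an integer less than $1$, hence zero.

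We may also replace an edge $e$ by parallel copies whose weights sum to $w_e$, scaling $\theta_e$ in proportion. This changes the cost of no solution.

Fix an embedding of $G$ in the sphere, and let $\Gamma$ be its barycentric subdivision. The \emph{nodes} of $\Gamma$ are the vertices, edges and faces of $G$, and two nodes are adjacent if they are incident in $G$. Every face of $G$ is bounded by a cycle, so $\Gamma$ is a simple triangulation. Its faces, called \emph{triangles}, are the triples $\{v,e,x\}$ of a mutually incident vertex, edge and face. Each edge of $G$ lies in four triangles. The words vertex, edge and face refer to $G$ unless we say otherwise.

A \emph{disc} $D$ is the set of triangles on one side of a cycle of $\Gamma$. This cycle is its \emph{boundary} $\partial D$. The nodes of $D$ are the nodes of its triangles, and those not on $\partial D$ form its \emph{interior}. A node is on $\partial D$ exactly when it lies both in a triangle of $D$ and in a triangle outside $D$. A \emph{chord} of $D$ is a path of $\Gamma$ that joins two distinct nodes of $\partial D$ and otherwise runs strictly inside $D$. It splits $D$ into two smaller discs.

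A \emph{region} is a disc or the set of all triangles; the latter is called \emph{the sphere} and has empty boundary. A \emph{decomposition} is a rooted binary tree of regions whose root is the sphere, whose leaves are single triangles, and in which each inner region is the disjoint union of its two children. For any region $D$ that is the disjoint union of discs $D_1$ and $D_2$, we have:
\begin{itemize}
\item[$(*)$] A node of $D_i$ that also belongs to $D_{3-i}$ or to $\partial D$ lies on $\partial D_i$.
\end{itemize}

To \emph{cut} a path or cycle into $\ell$ paths is to partition its sequence of nodes into $\ell$ consecutive segments. We use two standard facts.

\begin{lemma}[Sperner]\label{lem:sperner}
Cut the boundary of a disc $D$ into three nonempty paths, colored $1$, $2$ and $3$. For any coloring of the interior with these colors, some triangle of $D$ has all three colors.
\end{lemma}
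\begin{proof}
Exactly one side of a triangle on $\partial D$ joins the colors $1$ and $2$, and every side not on $\partial D$ is shared by two triangles of $D$. So some triangle has an odd number of sides joining $1$ and $2$. It has all three colors.
\end{proof}

\begin{lemma}\label{lem:shortcut}
If a walk is a concatenation of paths $P_1,\dots,P_s$, then some path with the same ends can be cut into subpaths of distinct $P_j$.
\end{lemma}
\begin{proof}
Among the walks with these ends that consist of subpaths of distinct $P_j$, take a shortest one. If it repeated a node, we could remove the portion between the two visits.
\end{proof}

\section{Growing the moats}\label{sec:moats}

\paragraph{Growth.}
Fix a face $r$. View each edge of the dual graph as a segment of length $w_e$, and let the \emph{height} of a point be its distance from $r$. Along a dual edge, the height rises with slope one from both ends to a peak, which may be one of the ends. Let $0=t_0<t_1<\dots<t_p$ be the heights of all faces and all peaks. Subdivide each dual edge at every inner point whose height is one of the $t_i$. In $G$, this replaces each edge by at most $2p$ parallel copies, so the size stays polynomial. We call the resulting graph \emph{layered}, and from now on $G$ and $\Gamma$ refer to it.

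A face of height $t_i$ has \emph{level} $i$. Every edge now separates a \emph{lower} face of some level $i-1$ from an \emph{upper} face of level $i$, and has weight $t_i-t_{i-1}$. Only $r$ has level $0$. Every other face is the upper face of some edge, namely the last edge of a shortest dual path from $r$. Fix one such edge as its \emph{parent edge}. The \emph{descent} from a face $x$ is the path of $\Gamma$ that goes from $x$ to its parent edge, then to the lower face of that edge, and so on until $r$.

For $i\ge1$, a \emph{hill} of level $i$ is a component of the subgraph of the dual induced by the faces of level at least $i$. The \emph{moat} $M_H$ of a hill $H$ is the set of edges with exactly one face in $H$.

\begin{lemma}\label{lem:moats}
Let $H$ be a hill.
\begin{enumerate}
\item[(a)] $M_H$ is a cycle of $G$, and $H$ is the set of faces on the side not containing $r$. Every edge lies on exactly one moat, and all edges of a moat $M$ have the same weight $y_M$.
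\item[(b)] Any two hills are nested or disjoint.
\item[(c)] If the descent from a face $x$ meets $H$, then $x\in H$.
\item[(d)] If a face of minimum level among those incident with a vertex or edge $u$ is in $H$, then all faces incident with $u$ are in $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H$ have level $i$. The descent from a face outside $H$ stays within the level-$i$ hill of that face, if there is one, and then visits only levels below $i$. So it avoids $H$, which proves (c). It also shows that the complement of $H$ is connected in the dual. Thus $M_H$ is a minimal cut of the dual, that is, a cycle of $G$. Each of its edges has its upper face at level $i$ and has weight $t_i-t_{i-1}$. Conversely, an edge with upper face at level $i$ lies on the moat of the level-$i$ hill containing that face. This proves (a). Part (b) is immediate. For (d), the faces incident with $u$ are connected in the dual and all have level at least $i$.
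\end{proof}

In the language of~\cite{BHM11}, every edge is fully colored by the moats. Hence every edge set $F$ satisfies
\begin{equation}\label{eq:bill}
w(F)=\sum_M y_M\,|F\cap M|.
\end{equation}

\paragraph{Arcs and walls.}
We regard a moat also as a cycle of $\Gamma$, alternating between vertices and edges. An \emph{arc} is a path contained in a moat. A \emph{wall} is a path contained in a descent; it alternates between faces and edges, and its edges lie on distinct moats. Every single node is an arc or a wall. Given edge sets $F$ and $W$, a path of $\Gamma$ is \emph{clean for $(F,W)$} if it is
\begin{itemize}
\item a single node,
\item a wall all of whose edges are in $W$, or
\item an arc none of whose edges is in $F\cup W$.
\end{itemize}
Subpaths of clean paths are clean.

Let $\RR_q$ consist of the sphere and of all discs whose boundary can be cut into at most $q$ arcs and walls. There are polynomially many arcs and walls, so $\RR_q$ can be listed in time $N^{O(q)}$.

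\section{Constructing the decomposition}\label{sec:structure}

In this section we prove Theorem~\ref{thm:structure}. Fix $F$ and $m$. The construction depends on $F$ and is used only in the analysis of our algorithms.

\paragraph{Step 1: assigning prizes.}
For a set $R$ of nodes and a moat $M$, let $M[R]$ be obtained from the cycle $M$ by deleting the nodes outside $R$. A component $K$ of $M[R]$ is either the whole cycle or a path. Define
\[
\phi(K)=\begin{cases}|F\cap K|&\text{if $K$ is the whole cycle,}\\ \max\{|F\cap K|-m,\,0\}&\text{if $K$ is a path,}\end{cases}
\qquad
\Phi(R)=\sum_M y_M\sum_{K}\phi(K),
\]
where the inner sum is over the components of $M[R]$. An edge $e\in R$, lying in a component $K$ of $M[R]$, is \emph{dark} in $R$ if either
\begin{itemize}
\item $K$ is the whole cycle and $|F\cap K|\ge m$, or
\item $K$ is a path, and each of the two sides of $e$ in $K$ contains at least $m$ edges of $F$.
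\end{itemize}

\begin{lemma}\label{lem:prize}
For every set $R$ of nodes:
\begin{enumerate}
\item[(a)] $0\le\Phi(R)\le w(F)$.
\item[(b)] If $R_1,R_2\subseteq R$ are disjoint, then $\Phi(R_1)+\Phi(R_2)\le\Phi(R)$.
\item[(c)] If $S$ is a set of edges that are dark in $R$ and lie on distinct moats, then $\Phi(R\setminus S)\le\Phi(R)-m\,w(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from~\eqref{eq:bill}. For (b), let $K$ be a component of $M[R]$, and let $K_1,K_2,\dots$ be the components of $M[R_1]$ and $M[R_2]$ inside it. They are disjoint. If $K$ is the whole cycle, then $\sum_j\phi(K_j)\le\sum_j|F\cap K_j|\le\phi(K)$. If $K$ is a path, then so is each $K_j$, and $\sum_j\phi(K_j)\le\phi(K)$ because $s\mapsto\max\{s-m,0\}$ is nondecreasing and superadditive.

For (c), delete a dark edge $e$ from its component $K$. A cycle with $s\ge m$ edges of $F$ has value $s$ and becomes a path of value at most $s-m$. A path with $s_1,s_2\ge m$ edges of $F$ on the two sides of $e$ has value at least $s_1+s_2-m$ and becomes two paths of total value $s_1+s_2-2m$. In both cases $\Phi$ drops by at least $m\,y_M=m\,w_e$. Only the term of the moat of $e$ changes, so the drops add up over $S$.
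\end{proof}

\paragraph{Step 2: reaching the boundary.}
In Steps 2 and 3, fix a disc $D$ with boundary $Z$ and interior $R$ such that $r\notin R$. Darkness refers to this $R$. Note that every neighbor of a node of $R$ is in $R$ or on $Z$.

A moat is \emph{light} if all its nodes are in $R$ and it has fewer than $m$ edges of $F$. Since $r\notin R$, the hill of a light moat lies strictly inside $D$. An \emph{island} is a maximal hill among those with light moats. Islands are pairwise disjoint by Lemma~\ref{lem:moats}(b). A node is \emph{buried} in an island $H$ if it is a face of $H$, or a vertex or edge all of whose incident faces are in $H$. Buried nodes lie in $R$. The edges of $M_H$ are not buried in any island.

A \emph{leg} is a walk in $\Gamma$ that ends on $Z$ and whose other nodes lie in $R$ and form a concatenation of at most two arcs and at most one wall. We require that each of these arcs contain at most $m$ edges of $F$, and that all edges of the wall be dark.

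\begin{lemma}\label{lem:legs}
A leg starts at every node of $D$ that is not buried. The legs can be chosen so that, for every island $H$, the legs of all edges of $M_H$ end at the same node.
\end{lemma}
\begin{proof}
A node of $Z$ is its own leg. Next let $x\in R$ be an unburied face. Follow the descent from $x$ until the first node that is on $Z$ or is a non-dark edge of $R$. Such a node exists because $r\notin R$. If it is on $Z$, we are done. Otherwise it is an edge $e$, and by Lemma~\ref{lem:moats}(c) its moat $M$ belongs to a hill containing $x$. As $x$ is unburied, $M$ is not light. Since $e$ is not dark either, the component of $M[R]$ containing $e$ is not the whole cycle. So it is a path, and one side of $e$ has fewer than $m$ edges of $F$. Follow $M$ from $e$ in that direction until $Z$ is reached. This leg uses one wall and one arc.

Now let $H$ be an island, and fix an edge $e_H$ of $M_H$. From any edge of $M_H$, follow $M_H$ to $e_H$, step to the lower face of $e_H$, and continue with the leg of that face. The face is unburied by Lemma~\ref{lem:moats}(d), because $e_H$ is. The additional arc has fewer than $m$ edges of $F$.

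From any other unburied vertex or edge of $R$, step to an incident face of minimum level, which is again unburied by Lemma~\ref{lem:moats}(d), and continue with its leg. The additional arc is a single node.
\end{proof}

\paragraph{Step 3: finding a balanced chord.}

\begin{lemma}\label{lem:chord}
Suppose $Z$ is cut into $\ell\ge6$ segments. Then $D$ has a chord $P$ with the following properties.
\begin{enumerate}
\item[(a)] Each of the two paths of $Z$ between the ends of $P$ meets at most $2\ell/3+1$ segments.
\item[(b)] The inner nodes of $P$ can be cut into at most four arcs, each with at most $m$ edges of $F$, and at most two walls whose edges are all dark.
\end{enumerate}
\end{lemma}
\begin{proof}
Number the segments $1,\dots,\ell$ along $Z$. Group them into three consecutive blocks of at least $\lfloor\ell/3\rfloor$ segments each, and give the nodes of the $i$th block color $i$. Give each unburied node of $R$ the color of the end of its leg from Lemma~\ref{lem:legs}. For each island $H$, all edges of $M_H$ then have the same color; give this color to the nodes buried in $H$.

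By Lemma~\ref{lem:sperner}, some triangle $\{v,e,x\}$ of $D$ has all three colors. If the face $x$ were in an island $H$, then $e$ would be on $M_H$ or buried in $H$, and would have the color of $x$. So $x$ is in no island, and therefore none of $v,e,x$ is buried. Their legs end at nodes $z_1,z_2,z_3$ of $Z$, where $z_i$ has color $i$.

Let $z_i$ lie in segment number $p_i$. The three gaps $p_2-p_1$, $p_3-p_2$ and $\ell+p_1-p_3$ sum to $\ell$. Each is at most $\ell-\lfloor\ell/3\rfloor-1<2\ell/3$, as it spans at most two blocks. Let $d$ be the largest gap, and let $z,z'$ be the two corresponding nodes. Then $d$ and $\ell-d$ both lie in $[\ell/3,2\ell/3]$. The two paths of $Z$ between $z$ and $z'$ meet $d+1$ and $\ell-d+1$ segments, which gives (a). Since $\ell/3\ge2$, both paths have inner nodes.

Join the legs ending at $z$ and $z'$ by a side of the triangle. This gives a walk from $z$ to $z'$ whose inner nodes lie in $R$. If it has inner nodes, apply Lemma~\ref{lem:shortcut} to them to obtain a chord satisfying (b). If it has none, it is a side of a triangle of $D$ that is not part of $Z$, so it is itself a chord.
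\end{proof}

\paragraph{Step 4: recursing.}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Start with $W=\emptyset$. Split the sphere into one triangle containing $r$ and the complementary disc. Neither has $r$ in its interior, and both boundaries consist of three single nodes. We repeatedly split a disc that is not a single triangle along a chord, and we maintain that every boundary created so far can be cut into at most $45m$ clean paths.

Let $D$ be the disc to be split, with boundary $Z$ and interior $R$. We will add to $W$ only inner nodes of the chord. No node of $R$ lies on an earlier boundary. Hence $R\cap W=\emptyset$ before the split, and earlier boundaries stay clean after it. Cut $Z$ into $\ell\le45m$ clean paths.

Suppose $\ell\le5$. Take consecutive nodes $a,b$ of $Z$ and the triangle $\{a,b,u\}$ of $D$ that contains them. If $u\in R$, then $a,u,b$ is a chord. If $u$ is on $Z$, then $au$ or $bu$ is a chord, since $D$ is not a single triangle. Split along this chord and leave $W$ unchanged. Each new boundary can be cut into at most $\ell+2\le7$ clean paths.

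Suppose $\ell\ge6$. Split along the chord of Lemma~\ref{lem:chord}, and add the edges of its at most two walls to $W$. These walls become clean. The arcs of the chord are disjoint from the walls, so each of them, cut at its edges of $F$, gives at most $2m+1$ clean paths. Each new boundary can thus be cut into at most
\[
\tfrac23\cdot45m+1+4(2m+1)+2=38m+7\le45m
\]
clean paths.

The process ends because the discs shrink. It remains to bound $w(W)$. Let $R_1,R_2$ be the interiors of the two parts of $D$. Let $S$ be the edge set of the heavier wall added in the split, or $S=\emptyset$ if there is none. The sets $R_1,R_2$ are disjoint subsets of $R\setminus S$. By Lemma~\ref{lem:prize}(b) and (c), the weight added to $W$ is at most
\[
2w(S)\le\frac2m\bigl(\Phi(R)-\Phi(R_1)-\Phi(R_2)\bigr).
\]
These bounds telescope over the decomposition, and Lemma~\ref{lem:prize}(a) gives $w(W)\le2w(F)/m$.
\end{proof}

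\section{The PTAS for planar balanced partitioning}\label{sec:part}

Let $B=\lceil n/k\rceil$, $m=\lceil2/\eps\rceil$ and $q=45m$. We search for a cheap edge set $Y$ such that the components of $G-Y$ can be packed into $k$ parts.

\paragraph{Profiles.}
A component with $s$ vertices is \emph{small} if $s<\delta B$, \emph{oversized} if $s>B$, and \emph{large} otherwise. Round the size of a large component down to the form $\delta B(1+\delta)^j$ with $j\ge 0$ an integer. There are $J=O(\delta^{-1}\log\delta^{-1})$ rounded sizes. The \emph{profile} of a collection of components records the number of oversized ones and the number of large ones of each rounded size. A profile is \emph{packable} if it has no oversized component and its rounded sizes fit into $k$ bins of capacity $B$. There are $n^{O(J)}$ profiles. We can compute the least number of bins for all of them in time $n^{O(J)}$, by dynamic programming that removes the contents of one bin at a time.

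\begin{lemma}\label{lem:pack}
If the components of $G-Y$ have a packable profile, then they can be grouped into $k$ parts of size at most $(1+\delta)B$. The resulting cut has weight at most $w(Y)$.
\end{lemma}
\begin{proof}
Pack the large components according to their rounded sizes. Each part then has at most $(1+\delta)B$ vertices. Add the small components one at a time to a currently smallest part. Such a part has at most $n/k\le B$ vertices before the addition, and at most $(1+\delta)B$ after it. Every edge between different parts is in $Y$.
\end{proof}

\paragraph{Signatures.}
Let $D$ be a region and $Y$ a set of edges that are nodes of $D$. The \emph{cost} of $Y$ in $D$ is the sum of $w_e/4$ over all triangles of $D$ whose edge $e$ is in $Y$. On the sphere this is $w(Y)$. Let $\Gamma(D,Y)$ be the following subgraph of $\Gamma$. Its nodes are the vertices of $D$ and the edges of $D$ outside $Y$, and a vertex and an edge are joined if they lie in a common triangle of $D$. The \emph{signature} of $Y$ in $D$ consists of:
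\begin{enumerate}
\item the edges of $Y$ on $\partial D$;
\item the partition of the nodes of $\Gamma(D,Y)$ on $\partial D$ according to their components;
\item for each component meeting $\partial D$, its number of vertices in the interior of $D$;
\item the profile of the components that avoid $\partial D$.
\end{enumerate}
On the sphere, the signature is just the profile of the components of $G-Y$.

A signature is \emph{admissible} if $\partial D$ can be cut into at most $q$ paths, each of which is a single node, a wall with all its edges in $Y$, or an arc with no edge in $Y$. Each such path meets at most one component of $\Gamma(D,Y)$. Hence the number of pairs of a region in $\RR_q$ and an admissible signature is $N^{O(q+J)}$.

Let $D$ be the disjoint union of discs $D_1,D_2$. Sets $Y_1$ in $D_1$ and $Y_2$ in $D_2$ are \emph{compatible} if they agree on the nodes shared by $D_1$ and $D_2$.

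\begin{lemma}\label{lem:merge}
Compatibility depends only on the signatures of $Y_1$ and $Y_2$. For compatible sets, these signatures determine the signature of $Y_1\cup Y_2$ in $D$, and the cost of $Y_1\cup Y_2$ is the sum of the two costs.
\end{lemma}
\begin{proof}
By $(*)$, shared nodes lie on both boundaries, so the first claim holds. The graph $\Gamma(D,Y_1\cup Y_2)$ is the union of $\Gamma(D_1,Y_1)$ and $\Gamma(D_2,Y_2)$. Its components arise by merging components that share a node, which item 2 determines. The size of a merged component is the sum of the counts in item 3 plus its number of vertices on $\partial D_1\cup\partial D_2$. By $(*)$ again, every node of $\partial D$ is on $\partial D_1\cup\partial D_2$. So we know how each merged component meets $\partial D$, and those that avoid it are added to the sum of the two profiles. Costs add because $D_1$ and $D_2$ share no triangle.
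\end{proof}

\begin{algorithm}
\caption{\textsc{Planar-Partition}}\label{alg:part}
\begin{algorithmic}[1]
\STATE Make $G$ layered and list $\RR_q$. The table keeps, for each region and admissible signature, the cheapest edge set offered to it.
\STATE For each single triangle, offer the empty set and the set consisting of its edge.
\FOR{each other $D\in\RR_q$, in order of increasing number of triangles}
\FOR{each partition of $D$ into discs $D_1,D_2\in\RR_q$ and all compatible entries $Y_1,Y_2$ for them}
\STATE Offer $Y_1\cup Y_2$ for $D$ if its signature is admissible.
\ENDFOR
\ENDFOR
\STATE Take the cheapest entry $Y$ for the sphere with a packable profile, and output the partition given by Lemma~\ref{lem:pack}.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:part}]
Algorithm~\ref{alg:part} runs in time $N^{O(q+J)}$. Let $F$ be the set of edges cut by an optimal perfectly balanced partition. Take $W$ and a decomposition from Theorem~\ref{thm:structure}, and let $Y^*=F\cup W$. Then $w(Y^*)\le(1+\eps)\OPT$. Each component of $G-Y^*$ lies within one part of the optimal partition, so their profile is packable.

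Every region $D$ of the decomposition belongs to $\RR_q$, and the restriction of $Y^*$ to $D$ has an admissible signature, because $\partial D$ can be cut into at most $q$ clean paths. By induction from the leaves, using Lemma~\ref{lem:merge}, the table has an entry for $D$ with this signature and no greater cost. In particular, the sphere has a packable entry of weight at most $w(Y^*)$. Lemma~\ref{lem:pack} completes the proof.
\end{proof}

\section{The PTAS for planar unique games}\label{sec:label}

Let $m=\lceil2\Delta/\eps\rceil$ and $q=45m$, and make $G$ layered. An \emph{assignment} gives each vertex a label, each edge a pair of labels or the symbol $\bot$, and each face a fixed dummy value. It is \emph{valid} if the pair of every edge that has one agrees with the labels of its ends. A vertex with label $a$ costs $c_v(a)$. An edge costs $\theta_e(a,b)$ if it has the pair $(a,b)$, and $\Delta w_e$ if it has $\bot$. Faces cost nothing. The restriction of a valid assignment to the vertices is a labeling of no greater cost.

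Validity can be checked triangle by triangle. We also spread the cost of each node evenly over the triangles containing it, so that the cost of an assignment is a sum over triangles.

A \emph{state} is a region $D\in\RR_q$ together with an assignment $\sigma$ to $\partial D$, such that $\partial D$ can be cut into at most $q$ paths of the following kinds:
\begin{itemize}
\item a single node;
\item a wall on which every edge has the value $\bot$;
\item an arc on which $\sigma$ is valid and every edge $e$ has a pair of the form $(a,\pi_e(a))$.
\end{itemize}
Since each $\pi_e$ is a permutation, the values on an arc of the last kind are determined by the value of its first node. So there are $N^{O(q)}$ states.

\begin{proof}[Proof of Theorem~\ref{thm:label} for planar graphs]
For a single triangle $D$, let $T(D,\sigma)$ be the cost of the triangle if $\sigma$ is valid on it, and $\infty$ otherwise. For any other state let
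\[
T(D,\sigma)=\min\bigl\{T(D_1,\sigma_1)+T(D_2,\sigma_2)\bigr\}.
\]
The minimum is over pairs of states such that $D$ is the disjoint union of the discs $D_1,D_2$, and any two of $\sigma,\sigma_1,\sigma_2$ agree wherever both are defined. The table takes time $N^{O(q)}$ to fill.

By induction, every finite $T(D,\sigma)$ is the cost, summed over the triangles of $D$, of an assignment to the nodes of $D$ that extends $\sigma$ and is valid on these triangles. Indeed, by $(*)$ the assignments for $D_1$ and $D_2$ agree on their shared nodes and agree with $\sigma$. The entry for the sphere therefore yields a labeling of cost at most its value.

Let $f$ be an optimal labeling and $F$ its set of violated edges, so that $w(F)\le\OPT$. Take $W$ and a decomposition from Theorem~\ref{thm:structure}. Let $\sigma^*$ give the vertices their labels under $f$, the edges of $W$ the value $\bot$, and all other edges the labels of their ends. This assignment is valid and costs at most $\OPT+\Delta w(W)\le(1+\eps)\OPT$. Each region of the decomposition, with the restriction of $\sigma^*$ to its boundary, is a state, because clean paths are of the three kinds above. By induction from the leaves, the entry for the sphere is at most the cost of $\sigma^*$.
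\end{proof}

\subsection{Extension to bounded-genus graphs}

We use the following known facts, for fixed Euler genus $g$.
\begin{itemize}
\item An embedding of minimum Euler genus can be found in polynomial time~\cite{Moh99}, and so can a shortest nonseparating cycle for given nonnegative edge lengths~\cite{Tho90}.
\item A cycle is nonseparating exactly when it is nonzero in $\mathbb{Z}_2$-homology. The graph left by deleting the vertices of such a cycle embeds in a surface of smaller Euler genus, and an embedded graph with no such cycle is planar (see~\cite{MT01}).
\item Given weights $w$, lengths $x$ and $\rho>0$, one can delete in polynomial time edges of weight $O_g(\sum_e w_ex_e/\rho)$ so that any two vertices of a remaining component are at distance at most $\rho$ in the original graph~\cite{KPR93}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:label} for bounded genus]
We obtain the ratio $1+2\eps$ by induction on the Euler genus. Components are solved separately, and the planar case is settled above. Here we work with the input graph itself. Consider the dual pair of linear programs
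\[
\max\Bigl\{\sum_C z_C:\ \sum_{C\ni e}z_C\le w_e\ \ \forall e,\ z\ge0\Bigr\}
=\min\Bigl\{\sum_e w_ex_e:\ \sum_{e\in C}x_e\ge1\ \ \forall C,\ x\ge0\Bigr\},
\]
where $C$ ranges over the nonseparating cycles. Let $\nu$ be their value. The ellipsoid method finds an optimal $x$, and an optimal $z$ of polynomial support.

Let $W_0$ consist of the edges with $x_e\ge1/4$ and the edges deleted by the third fact for $\rho=1/4$. Then $w(W_0)\le\kappa\nu$, where $\kappa$ depends only on $g$. We claim that $G-W_0$ is planar. In a component $K$ of it, fix a vertex $s$ and a shortest path in $G$ from $s$ to each vertex of $K$. Every edge of $K$ forms, with two of these paths, a closed walk of length less than $1$. Modulo $2$, this walk is a sum of cycles of length less than $1$, so it is zero in homology. Every cycle of $K$ is a sum of such walks. Hence $K$ has no nonseparating cycle, which proves the claim.

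Let $m'=\lceil\kappa\Delta/\eps\rceil$. We output the best of the following labelings.
\begin{enumerate}
\item The labeling given by the planar algorithm on $G-W_0$.
\item For each cycle $C$ with $z_C>0$ and each labeling of $V(C)$ that violates at most $m'$ edges of $C$: fix these labels, add the cost of each edge leaving $V(C)$ to the vertex costs of its other end, and solve $G-V(C)$ recursively.
\end{enumerate}
There are $N^{O(m')}$ recursive calls, and the depth is at most $g$.

Let $F$ be the set of edges violated by an optimal labeling. If $m'\nu\le w(F)$, then the first labeling costs at most $(1+\eps)\OPT+\Delta\kappa\nu\le(1+2\eps)\OPT$. Otherwise
\[
\sum_C z_C\,|F\cap C|\le w(F)<m'\nu,
\]
so some cycle with $z_C>0$ has fewer than $m'$ edges of $F$. The second option then tries the optimal labels on this cycle, and the induction hypothesis applies to the rest.
\end{proof}

\section{Hardness of faster schemes}\label{sec:hard}

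We reduce from \emph{matrix tiling}. The input is a $t\times t$ array of cells, with a nonempty set $S_p\subseteq\{1,\dots,h\}^2$ for each cell $p$. Each cell must receive an element of $S_p$ or a star. Horizontally adjacent unstarred cells must agree in the first coordinate, and vertically adjacent ones in the second. The goal is to maximize the number of unstarred cells. Marx~\cite{Mar07} proved that, under ETH, this problem has no PTAS with running time $2^{O(1/\eps)^d}N^{O(1/\eps)^{1-\beta}}$ for any $d,\beta>0$.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We first build an instance of uniform metric labeling with unit edge weights. The labels of a cell $p$ are $(p,s)$ for $s\in S_p$, and $(p,\star)$. A label that is not allowed at a vertex costs at least $11t^2$ there. Create a vertex $v_p$ that allows only the labels of $p$, at cost $1$ for $(p,\star)$ and $0$ for the others.

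For each \emph{ordered} pair $(p,p')$ of adjacent cells, add a path $v_p,u_1,\dots,u_h,v_{p'}$. Let $\xi(s)$ be the coordinate of $s$ in which $p$ and $p'$ must agree. The vertex $u_j$ allows, at no cost, the labels $(p,s)$ with $\xi(s)\ge j$, the labels $(p',s')$ with $\xi(s')<j$, and the two star labels $(p,\star)$ and $(p',\star)$. The graph is planar and has $P=4t(t-1)$ such paths.

A tiling with $b$ stars gives a labeling of cost $P+b$. If one end of a path is starred, its inner vertices take that star label. Otherwise $u_1,\dots,u_{\xi(s)}$ take the label $(p,s)$ of $v_p$, and the rest take the label of $v_{p'}$.

Conversely, consider a labeling of cost $P+b$ that uses only allowed labels. Each path has a violated edge, since its ends have different labels. Suppose a path has exactly one, and its ends have unstarred labels $(p,s)$ and $(p',s')$. If exactly $j$ inner vertices have the label $(p,s)$, then $\xi(s)\ge j\ge\xi(s')$. If the paths for $(p,p')$ and $(p',p)$ both have exactly one violated edge, then $\xi(s)=\xi(s')$. So starring one end of each path that has two or more violated edges gives a feasible tiling with at most $b$ stars.

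The optimal labeling costs at most $5t^2$, so a $(1+\eps)$-approximate one uses only allowed labels. It yields a tiling with at most $5\eps t^2$ more stars than the optimum. A checkerboard pattern leaves at least $t^2/2$ cells unstarred, so this tiling is $(1-10\eps)$-approximate. Marx's theorem now proves the claim for uniform metric labeling.

For unique games we must remove the vertex costs. Add two labels that are allowed nowhere. We can take each vertex cost to be a sum of at most two terms of the form ``pay $\lambda$ unless the label is in $A$'', with $|L\setminus A|\ge2$. For each term, choose a permutation whose set of fixed points is $A$. Attach to the vertex a new $3$-cycle with edges of weight $\lambda$, one carrying this permutation and two carrying the identity. The least cost of the cycle is $0$ if the label of the vertex is in $A$, and $\lambda$ otherwise. The graph remains planar, so the bound carries over.
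\end{proof}

\end{document}
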